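\documentclass[a4paper]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{problem}{Problem}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{Exact Minimum Cut Queries in Sparse Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A minimum cut oracle stores a graph so that a minimum cut between two query vertices can be found quickly. For undirected graphs, the Gomory--Hu tree records all the cut values in linear space. Directed graphs have no such tree. Even for sparse graphs with unit capacities, the known options have been to tabulate the answers in quadratic space or to spend at least linear time on a query.

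We improve on both options at once by a polynomial factor. There is a constant $\eps>0$ such that every directed multigraph with $m$ edges has a data structure of size $O(m^{2-\eps})$ that returns the exact minimum $(s,t)$-cut value in $O(m^{1-\eps})$ worst-case time. It can also list the edges of the cut. Queries are deterministic and always correct, the cut value is unrestricted, and the preprocessing takes expected polynomial time. The same bounds hold for vertex connectivity. The query algorithm is a local maximum flow computation, which we prune using intersections of minimum cuts to random sinks.
\end{abstract}

\section{Introduction}
Graph oracles are data structures that answer questions about pairs of vertices of a fixed graph. Typical questions are whether one vertex can reach the other, how far apart the two are, and how many edges must fail to separate them. Each question has two obvious solutions: we can store all the answers, or we can store the graph and solve every query from scratch. The basic issue is whether anything useful lies in between.

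For \emph{minimum cuts} in undirected graphs, Gomory and Hu~\cite{GH61} showed in 1961 that one weighted tree encodes all the values. Directed cuts lack the symmetry behind this result, and much less is known about them. We show that sparse directed graphs nevertheless have exact oracles with truly subquadratic space and truly sublinear query time.

\subsection{Problem Definitions and Motivation}
Let $G=(V,E)$ be a directed multigraph with $n$ vertices and $m$ edges. We assume that it has no loops or isolated vertices, so $n\le 2m$. An \emph{$(s,t)$-cut} is a set of edges that meets every path from $s$ to $t$. The minimum size of such a cut is denoted by $\lambda(s,t)$. It equals the maximum number of edge-disjoint paths from $s$ to $t$, which is the maximum flow value under unit capacities.

\begin{problem}[minimum cut oracle]\label{prob:cut}
Preprocess $G$ so that, for two distinct query vertices $s$ and $t$, one can return $\lambda(s,t)$. In the reporting version, one must also list a minimum $(s,t)$-cut.
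\end{problem}

\begin{problem}[vertex connectivity oracle]\label{prob:vertex}
Preprocess $G$ so that, for two distinct query vertices $s$ and $t$, one can return the maximum number of internally vertex-disjoint paths from $s$ to $t$.
\end{problem}

These numbers measure how many link or node failures a connection can survive. In dense graphs both problems need $\Omega(n^2)$ bits, since a bipartite graph with all edges oriented the same way can be recovered from the answers. The interesting case is therefore $m=O(n)$, where the table of answers is far larger than the graph.

\subparagraph{Related problems.}
Deciding whether $\lambda(s,t)>0$ is the \emph{reachability oracle} problem. P\u{a}tra\c{s}cu~\cite{Pat11} asked whether sparse graphs admit efficient reachability queries in subquadratic space. For paths of at most $\ell$ edges, Goldstein et al.~\cite{GKLP17} obtained space $S$ and query time $T$ with $ST^{2/(\ell-1)}=O(n^2)$. They conjectured that this is optimal, and noted that only the two obvious solutions would then remain for unbounded $\ell$.

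\subsection{Previous and Related Results}
In undirected graphs, the Gomory--Hu tree gives the values in Problem~\ref{prob:cut} with $O(n)$ space and constant query time. See~\cite{AKT20} for the relation between such trees and general oracles. Undirected vertex connectivities up to a threshold $k$ can be stored in $\tilde O(kn)$ space with fast queries; see~\cite{PSY22}.

Bencz\'ur~\cite{Ben95} showed that cut trees do not exist for directed graphs. Most work on the directed case concerns the time needed to fill in the whole table. Cheung, Lau and Leung~\cite{CLL13} do this in $\tilde O(m^\omega)$ time by network coding, where $\omega$ is the matrix multiplication exponent. Further algorithms compute the values up to a threshold~\cite{AGI19,AJ23}. At the other extreme, one query can be solved from scratch in $m^{1+o(1)}$ time~\cite{CKL22}. Local algorithms~\cite{FNS20} take sublinear time when the cut and one of its sides are both small. Georgiadis et al.~\cite{GKK26} combine local search with sampling and inclusion-minimal cuts to compute edge-connected components. We know of no earlier solution to Problem~\ref{prob:cut} or~\ref{prob:vertex} on general sparse directed graphs with $n^{2-\Omega(1)}$ space and $n^{1-\Omega(1)}$ query time.

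Recently, Alman and Vassilevska Williams~\cite{AV26} gave a data structure for inner products between $N$ vectors of small polynomial dimension. It uses polynomially less than $N^2$ space, and a query is polynomially faster than reading the two vectors. Follow-up work extends the range of parameters and gives more applications~\cite{Maj26,MMDS26}. This data structure is one of our tools.

\subsection{Our Results}
We use a word RAM with $\Theta(\log m)$-bit words, and we measure space in words.

\begin{theorem}\label{thm:main}
There is a constant $\eps>0$ with the following property. Every directed multigraph with $m$ edges can be preprocessed in expected polynomial time into a data structure of size $O(m^{2-\eps})$ that returns $\lambda(s,t)$ in $O(m^{1-\eps})$ worst-case time. A minimum $(s,t)$-cut can be listed in $O(\lambda(s,t))$ additional time. Queries are deterministic and always correct.
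\end{theorem}

Problem~\ref{prob:vertex} and small integer capacities follow by standard reductions (Corollary~\ref{cor:more}). The theorem also contains a reachability oracle with the same bounds. That special case needs only a small part of the construction, and our contribution is the exact computation of cuts of any size. The result is qualitative: the proof gives $\eps=10^{-11}$, and we have not optimized it. We leave arbitrary capacities open.

The proof has three parts. Vertices of high degree are few and can be tabulated, so suppose that $s$ and $t$ have low degree.
\begin{enumerate}
\item We take minimum cuts from $s$ to $K$ random sinks. For a vertex $w$, we intersect the sink sides that contain $w$. Few edges enter this intersection, and we call their heads the \emph{guards} of $w$. For a random $t$, only about a $1/K$ fraction of the vertices lie on the sink side of the $(s,t)$-cut while having a guard outside it. Guards can be computed from inner products in time polynomially less than $K$.
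\item We search for augmenting paths backwards from $t$. Guards tell us which vertices need not be explored, and edges from guards serve as shortcuts over long paths. A few shortcuts may cross the minimum cut and inflate the flow. If the minimum cut is unique, then every inflated flow exposes a faulty vertex, so a few rounds of repair suffice.
\item A small random perturbation makes the minimum cut unique for most pairs. We store the answers for the few pairs on which anything goes wrong.
\end{enumerate}
Pruning a search with information about a few preselected vertices is a well-known heuristic for shortest paths and reachability~\cite{GH05,HST21}. Sampling a vertex from a long search, in the hope that it avoids an unknown small set, is the idea behind the local cut algorithm of Forster et al.~\cite{FNS20}.

\section{Technical Preliminaries}\label{sec:prelim}
Throughout, $m$ is sufficiently large. For $Y\subseteq V$, let $\partial Y$ be the set of edges entering $Y$. Its size is submodular:
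\[
|\partial(X\cap Y)|+|\partial(X\cup Y)|\le|\partial X|+|\partial Y|.
\]
A \emph{sink side} of $(s,t)$ is a set $Y$ with $t\in Y$, $s\notin Y$ and $|\partial Y|=\lambda(s,t)$. The minimum $(s,t)$-cuts are exactly the sets $\partial Y$ for sink sides $Y$. By submodularity, there is a smallest sink side $T_{st}$ and a largest sink side $F_{st}$. We put $T_{ss}=\emptyset$. A pair of distinct vertices is \emph{isolated} if its minimum cut is unique as a set of edges. In that case $\partial T_{st}=\partial F_{st}$, although $T_{st}$ and $F_{st}$ may differ.

Fix a source $s$. A set $Y\subseteq V\setminus\{s\}$ is \emph{tight} if $|\partial Y|\le|\partial X|$ whenever $Y\subseteq X\subseteq V\setminus\{s\}$. The set $V\setminus\{s\}$ and all the sets $T_{st}$ are tight. The next lemma is a standard uncrossing argument.

\begin{lemma}\label{lem:tight}
Let $Y$ and $Y'$ be tight. (i) $|\partial Y|$ is at most the out-degree of $s$. (ii) $Y\cap Y'$ is tight. (iii) If $Y'\subseteq Y$ and $Y'$ contains the head of every edge of $\partial Y$, then $\partial Y'=\partial Y$.
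\end{lemma}
\begin{proof}
For (i), take $X=V\setminus\{s\}$. For (ii), submodularity and the tightness of $Y$ give $|\partial(X\cap Y)|\le|\partial X|$ for every $X\subseteq V\setminus\{s\}$, and likewise for $Y'$. If $X\supseteq Y\cap Y'$, applying both inequalities gives $|\partial(Y\cap Y')|=|\partial(X\cap Y\cap Y')|\le|\partial X|$. In (iii) we have $\partial Y\subseteq\partial Y'$, while $|\partial Y'|\le|\partial Y|$ because $Y'$ is tight.
\end{proof}

Fix a prime $p$ between $m^{10}$ and $2m^{10}$, and write $\F=\F_p$. Membership in a sink side can be expressed by linear algebra over $\F$. This follows from the rank formula of Cheung, Lau and Leung~\cite{CLL13} (see also~\cite{Akm24}). We include the proof because we need two sources at a time.

\begin{lemma}\label{lem:linear}
Let $\kappa\le\sqrt m$. Consider a graph with at most $2m$ vertices and $\kappa m$ edges, and a set $\Lambda$ of vertices with in- and out-degree at most $\kappa$. In randomized polynomial time we can compute subspaces $L_v(w),L'_v(w)\subseteq\F^{\kappa+1}$, for $v\in\Lambda$ and $w\in V$, such that with probability $1-O(1/m)$ the following hold for all $s,t\in\Lambda$ and $w\in V$:
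\begin{align*}
w\in T_{st}&\iff L_t(w)\not\subseteq L_t(s),\\
w\in F_{st}&\iff L'_s(w)\subseteq L'_s(t)\qquad\text{(for $s\ne t$)}.
\end{align*}
\end{lemma}
\begin{proof}
Let $B$ be the $E\times E$ matrix whose entry $(e,f)$ is a separate indeterminate if the head of $e$ is the tail of $f$, and zero otherwise. As a formal power series, entry $(e,f)$ of $W=(I-B)^{-1}$ is the sum of the weights of the walks that begin with $e$ and end with $f$. For $S\subseteq V\setminus\{t\}$, let $W_{S,t}$ be the submatrix whose rows are the edges with tail in $S$ and whose columns are the edges with head $t$. Let $\lambda(S,t)$ be the minimum size of a cut from $S$ to $t$.

The rank of $W_{S,t}$ is $\lambda(S,t)$. Indeed, splitting each walk at its first edge in a fixed minimum cut factors $W_{S,t}$ with inner dimension $\lambda(S,t)$. Conversely, take $\lambda(S,t)$ edge-disjoint paths from $S$ to $t$. Set the indeterminates of consecutive edges on these paths to one, and all the others to zero. Then $B$ is nilpotent, and the first and last edges of the paths index an identity submatrix of $W_{S,t}$.

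Now substitute random elements of $\F$. We need $\det(I-B)$ to stay nonzero, together with one minor of the adjugate for each $t\in\Lambda$ and each $S$ with $|S|\le2$. These are $O(m^3)$ polynomials of degree at most $\kappa^2m\le m^2$. By the Schwartz--Zippel lemma, all these ranks are preserved with probability $1-O(1/m)$.

For $w\ne t$, let $L_t(w)$ be the row space of $W_{\{w\},t}$, padded with zeros to length $\kappa+1$. Let $L_t(t)=\F^{\kappa+1}$. If $s,w\ne t$, then $w\in T_{st}$ holds exactly when $\lambda(\{s,w\},t)>\lambda(s,t)$, which gives the first equivalence. The cases $s=t$ and $w=t$ are immediate. For the second equivalence, use the same construction on the reversed graph, where the smallest sink side of $(t,s)$ is $V\setminus F_{st}$.
\end{proof}

Our last tool is the data structure of Alman and Vassilevska Williams~\cite{AV26}. We need a larger saving in space than their headline statement provides. Appendix~\ref{app:inner} therefore gives their construction, with a full proof, for our parameters.

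\begin{lemma}\label{lem:inner}
Let $D^{2\cdot10^7}\le N\le m^{O(1)}$. Vectors $x_1,\dots,x_N,y_1,\dots,y_N\in\F^D$ can be preprocessed in polynomial time into $O(N^2/D^2)$ words, so that any inner product $\langle x_i,y_j\rangle$ can be computed in $O(D^{5/6})$ time.
\end{lemma}

\section{Queries with a Unique Minimum Cut}\label{sec:unique}
We first consider isolated pairs of low-degree vertices, and we allow the data structure to fail on a small fraction of them.

\begin{theorem}\label{thm:unique}
Let $\kappa$ be an integer with $\log^2m\le\kappa\le m^{10^{-10}}$. Let $G$ have at most $2m$ vertices and $\kappa m$ edges, and let $\Lambda$ be a set of vertices with in- and out-degree at most $\kappa$. In randomized polynomial time we can build a data structure of size $O(m^2/\kappa)$ whose queries are deterministic and take $O(m/\kappa)$ time. The expected number of isolated pairs in $\Lambda\times\Lambda$ for which it fails to return the minimum cut is $O(m^2/\kappa)$.
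\end{theorem}

The rest of this section proves Theorem~\ref{thm:unique}. We may assume that $\Lambda\ne\emptyset$.

\subsection{A Data Structure for Guards}
Put $K=\kappa^{180}$. Draw $t_1,\dots,t_K$ uniformly from $\Lambda$ and $J$ uniformly from $\{0,\dots,K-1\}$, all independently. These choices are shared by all sources. The following objects depend on a source $s\in\Lambda$, which we omit from the notation. Let $T_0=V\setminus\{s\}$ and $T_i=T_{st_i}$ for $i\ge1$. For $w\ne s$ and $0\le j\le K$, let
\[
A_j(w)=\bigcap\,\{T_i : 0\le i\le j,\ w\in T_i\},\qquad A(w)=A_J(w).
\]
By Lemma~\ref{lem:tight}, each $A_j(w)$ is tight and $|\partial A_j(w)|\le\kappa$.

\begin{definition}
The set $H(w)$ of \emph{guards} of $w$ consists of the heads of the edges of $\partial A(w)$. The \emph{core edges} are the edges of $\partial T_0\cup\dots\cup\partial T_J$. The \emph{core vertices} are their endpoints, together with $s$. A vertex $w$ is \emph{bad} for a sink $t$ if $w\in T_{st}$ but $H(w)\not\subseteq T_{st}$.
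\end{definition}

There are $O(\kappa K)$ core edges and core vertices. Every edge of $\partial A(w)$ is a core edge, so every guard is a core vertex other than $s$. We now show that bad vertices are rare, using backwards analysis~\cite{Sei93}. Say that $w$ \emph{changes at} $j$ if $\partial A_j(w)\ne\partial A_{j-1}(w)$.

\begin{lemma}\label{lem:sample}
(i) With probability $1-m^{-\omega(1)}$, for all $s\in\Lambda$, every $w\ne s$ changes at no more than $\kappa^2$ indices. (ii) Fix $s$, and draw $t$ uniformly from $\Lambda$. The expected number of bad core vertices is $O(\kappa^3)$, and the expected number of edges with a bad head is $O(\kappa^3m/K)$.
\end{lemma}
\begin{proof}
Fix $s$ and $w$, and let $b_j=|\partial A_j(w)\setminus\partial A_{j-1}(w)|\le\kappa$. If $w$ changes at $j$, then by Lemma~\ref{lem:tight}(iii) some edge of $\partial A_{j-1}(w)$ has its head outside $A_j(w)$. This edge belongs to no later boundary. Hence there are at most $\kappa+\sum_jb_j$ changes.

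Condition on the multiset $\{t_1,\dots,t_j\}$ and on $t_{j+1},\dots,t_K$. This fixes $A_j(w)$ and $b_{j+1},\dots,b_K$, while the order of the first $j$ samples remains uniform. An edge of $\partial A_j(w)$ counts towards $b_j$ only if $j$ is the only index $i\le j$ for which $T_i$ contains $w$ but not the tail of the edge. This has conditional probability at most $1/j$. Since $2^x\le1+x$ on $[0,1]$, the conditional expectation of $2^{b_j/\kappa}$ is at most $1+1/j$. Applying this for $j=1,2,\dots,K$ in turn gives
\[
\E\bigl[2^{\sum_jb_j/\kappa}\bigr]\le\prod_{j=1}^K(1+1/j)=K+1.
\]
Thus $\sum_jb_j>\kappa(\kappa-1)$ has probability at most $(K+1)2^{1-\kappa}=m^{-\omega(1)}$. A union bound over $s$ and $w$ proves (i).

For (ii), the tuple $(J,t_1,\dots,t_J,t)$ has the same distribution as $(J,t_1,\dots,t_J,t_{J+1})$, so we may take $t=t_{J+1}$. A vertex that is bad for $t_{J+1}$ changes at $J+1$. Condition on $t_1,\dots,t_K$, and let $\beta$ be the largest number of changes of any vertex. Over the choice of $J$, each vertex is bad with probability at most $\beta/K$. Every core vertex other than $s$ is one of the at most $2\kappa K$ endpoints of $\partial T_0\cup\dots\cup\partial T_{K-1}$, and this set does not depend on $J$. The two conditional expectations are therefore at most $2\kappa\beta$ and $\kappa m\beta/K$. Finally, $\E[\beta]=O(\kappa^2)$ by (i), because $\beta\le K$ always holds.
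\end{proof}

We cannot afford to store $H(w)$ for all $s$ and $w$. Nor can we inspect all $K$ samples for each vertex, as that would cancel the factor $K$ gained in Lemma~\ref{lem:sample}. Inner products avoid both costs.

\begin{lemma}\label{lem:guards}
In randomized polynomial time we can build a data structure of size $O(m^2/\kappa)$ that, with probability $1-O(1/m)$, returns $H(w)$ in $O(\kappa^5K^{5/6})=O(\kappa^{155})$ time for all $s\in\Lambda$ and $w\ne s$.
\end{lemma}
\begin{proof}
We first implement a test for $z\in A_j(w)$, where $z$ is a core vertex and $j\le J$. The answer is negative for $z=s$. Otherwise it is negative exactly when some $i$ with $1\le i\le j$ has $z\notin T_i$ and $w\in T_i$.

Assume that Lemma~\ref{lem:linear} succeeds. For all $s,w,i$, draw $x_{s,i}$ from $L_{t_i}(s)^\perp$ and $y_{w,i}$ from $L_{t_i}(w)$, uniformly and independently. Let $y_w$ be the concatenation of $y_{w,1},\dots,y_{w,K}$, which has dimension $D=(\kappa+1)K$. Let $x_{s,z,j}$ be the vector whose $i$th block is $x_{s,i}$ if $i\le j$ and $z\notin T_i$, and zero otherwise.

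If $w\notin T_i$, then $\langle x_{s,i},y_{w,i}\rangle=0$. If $w\in T_i$, then $y_{w,i}\notin L_{t_i}(s)$ with probability at least $1-1/p$. In that case $\langle x_{s,i},y_{w,i}\rangle$ is uniform in $\F$ and independent of the other blocks. So, except with probability $2/p$,
\[
z\in A_j(w)\iff\langle x_{s,z,j},y_w\rangle=0.
\]
There are fewer than $m^3$ tests, so all of them are correct with probability $1-O(1/m)$.

There are $O(m\kappa K^2)$ vectors $x_{s,z,j}$. Split them into $O(\kappa K^2)$ batches of $N=2m$ vectors, and apply Lemma~\ref{lem:inner} to each batch and the vectors $y_w$, padding with zero vectors. The lemma applies because $D\le\kappa^{182}$. The space is $O(\kappa K^2m^2/D^2)=O(m^2/\kappa)$, and a test takes $O(\kappa K^{5/6})$ time. We also store $\partial T_0,\dots,\partial T_J$ for each source, in $O(m\kappa K)$ space in total.

To compute $\partial A_J(w)$, start with $j=0$ and $\partial A_0(w)=\partial T_0$. Given $\partial A_j(w)$, find by binary search the largest $j'\le J$ such that $A_{j'}(w)$ contains all the heads of $\partial A_j(w)$. Lemma~\ref{lem:tight}(iii) gives $\partial A_{j'}(w)=\partial A_j(w)$. If $j'=J$, we are done. Otherwise $w$ changes at $j'+1$, and
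\[
\partial A_{j'+1}(w)\subseteq\partial A_j(w)\cup\partial T_{j'+1}.
\]
We find the new boundary by testing the endpoints of these at most $2\kappa$ edges, and we continue from $j'+1$. By Lemma~\ref{lem:sample}(i), this uses $O(\kappa^3\log K)=O(\kappa^4)$ tests altogether.
\end{proof}

For every source $s$ and core vertex $z\ne s$, we store two more objects. The first is the set $H^*(z)\subseteq H(z)$ of guards that have a path to $z$ inside $A(z)$. The second is a basis of
\[
U(z)=\sum_{v\in A(z)}L'_s(v).
\]
These take $O(m\kappa^3K)$ space in total. We also store $G$. The last edge by which a path enters $A(w)$ lies in $\partial A(w)$, which gives the following property.
\begin{quote}
(G) Every path from $s$ to $w\ne s$ contains a core edge whose head is in $H(w)$. If $w$ is a core vertex, the head can be taken in $H^*(w)$.
\end{quote}

\subsection{The Query Algorithm}
Let $(s,t)$ be the query. Each core vertex is either \emph{open} or \emph{closed}, and other vertices are neither. Initially $s$ is open and all the other core vertices are closed. The algorithm runs $\kappa^4$ \emph{rounds}. Each round produces an $(s,t)$-cut and opens some vertices, and we return the smallest cut found.

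\subparagraph{Rounds.}
A round computes an integral flow in a network consisting of the edges of $G$, with unit capacity, and of \emph{shortcuts}, with infinite capacity. It starts with the zero flow and with a shortcut $(g,z)$ for each closed $z$ and each $g\in H^*(z)$. We omit shortcuts that would be loops. The round repeatedly searches for an augmenting path and augments by one unit, until a search fails. No shortcut will ever have tail $s$. Hence the flow value is at most $\kappa$, and a round has at most $\kappa+1$ searches.

As usual, an edge or shortcut gives a forward residual arc if it is not saturated, and a backward residual arc if it carries flow. The forward arcs of non-core edges of $G$ are \emph{hidden}. All other residual arcs are \emph{visible}, and we keep them in explicit lists.

\subparagraph{Searches.}
A search grows a set $X$ of vertices known to reach $t$ in the residual network, starting from $t$. Whenever a visible arc has its head in $X$, its tail is added at once. Hidden arcs are used only after they have been inspected. The following notions determine which ones we inspect.

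A \emph{port} is a vertex that is open, or that is not closed and is the tail of a visible arc with a closed head. A port $u$ \emph{feeds} a core vertex $z$ if there is a path of visible arcs from $u$ to $z$, possibly of length zero, on which every vertex after $u$ is closed. A core vertex is \emph{settled} if all the ports that feed it are in $X$. In particular, an open vertex is settled exactly when it is in $X$. Informally, exploring a settled vertex would lead nowhere new.

The search first computes the set $Q$ of settled vertices. It then repeats the following \emph{step}.
\begin{enumerate}
\item Choose a vertex $w\in X$ that is not closed and has $H(w)\not\subseteq Q$, together with an edge of $G$ into $w$ that has not been inspected in this search. Inspect the edge: if it carries no flow, add its tail to $X$.
\item With probability $\pi=K/(\kappa^9m)$, \emph{jump} at $w$. This means that we add the shortcuts $(g,w)$ for all $g\in H(w)$, extend $X$ along visible arcs, and recompute $Q$. The new shortcuts remain until the end of the round.
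\end{enumerate}
If $s\in X$, initially or after a step, the search ends and we augment along the simple path from $s$ to $t$ in the search tree. If $s\notin X$ and no step is possible, the search fails.

The flow is fixed during a search, and a jump adds no arc with a closed head. So the ports, and the vertices they feed, are also fixed during a search.

\subparagraph{Ending a round.}
When a search fails, the round outputs the edges of $G$ that enter $X\cup Q$ and carry flow. Next, decompose the flow into unit paths from $s$ to $t$, discarding cycles. Walk along each path backwards from $t$. \emph{Mark} a closed vertex $z$ if $U(z)$ is not contained in the sum of the spaces $U(z')$ of the closed vertices met earlier on the same walk. Finally, open all the marked vertices.

Each walk marks at most $\kappa+1$ vertices, since the spaces lie in $\F^{\kappa+1}$. Hence only $O(\kappa^6)$ vertices are open at any time.

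\subsection{Correctness and Query Time}
For now, assume that Lemmas~\ref{lem:linear} and~\ref{lem:guards} succeed. We prove three claims: every round finds a cut, a search jumps only a few times, and a round with too much flow makes progress.

\begin{claim}\label{cl:cut}
If a round ends with flow value $a$, then it outputs an $(s,t)$-cut of $G$ with at most $a$ edges.
\end{claim}
\begin{proof}
Let $Y=X\cup Q$. Then $t\in Y$. Also $s\notin Y$, because $s$ is open and is not in $X$.

No visible arc enters $Y$. To see this, take a visible arc $(u,z)$ with $z\in Y$. If $z\in X$, then $u\in X$. Otherwise $z\in Q\setminus X$, so $z$ is closed. If $u$ is not closed, then it is a port that feeds $z$, and so $u\in X$. If $u$ is closed, then every port that feeds $u$ also feeds $z$, and so $u\in Q$.

In particular no flow leaves $Y$, since the corresponding backward arc would be visible. The flow entering $Y$ is therefore $a$, and the output has at most $a$ edges.

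Now take any path in $G$ from $s$ to $t$. Let $w$ be its first vertex in $Y$, and let $e$ be its edge into $w$. Suppose that $e$ carries no flow. Its forward arc enters $Y$, so the arc is hidden and $e$ is not a core edge. If $w$ is closed, its shortcuts are visible and hence $H^*(w)\subseteq Y$. If $w$ is not closed, then $w\in X$ and $e$ was not inspected in the last search. As no step is possible, we have $H(w)\subseteq Q\subseteq Y$. In both cases, (G) shows that the path up to $w$ contains a core edge with its head in $Y$. By the choice of $w$ this edge is $e$, a contradiction. So $e$ carries flow and belongs to the output.
\end{proof}

\begin{claim}\label{cl:jumps}
A search makes $O(\kappa^7)$ jumps.
\end{claim}
\begin{proof}
Just before a jump at $w$, some guard $g\in H(w)$ is outside $Q$. Thus some port that feeds $g$ was outside $X$ when $Q$ was last computed. After the jump $g$ is in $X$, and hence so is this port. The number of ports in $X$ therefore grows between consecutive computations of $Q$, and it suffices to count the ports.

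Core edges and shortcuts have core vertices as tails. A port that is not open is not a core vertex, so its visible arc into a closed vertex is a backward arc. In other words, it receives flow from a closed vertex. Since $s$ is not closed, the flow leaving the set of closed vertices is at most the flow entering it.

We never inspect an edge into a closed vertex. Flow thus enters the closed vertices only along core edges and shortcuts, and any flow from outside this set comes from an open vertex. An augmentation raises the outflow of each vertex by at most one, so each open vertex sends at most $\kappa$ units. There are $O(\kappa^6)$ open vertices, and hence $O(\kappa^7)$ ports.
\end{proof}

\begin{claim}\label{cl:repair}
Let $(s,t)$ be isolated. Suppose that a round makes no jump at a bad vertex and ends with flow value greater than $\lambda(s,t)$. Then it marks a closed vertex that is bad.
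\end{claim}
\begin{proof}
Write $T=T_{st}$ and $F=F_{st}$. Only $\lambda(s,t)$ edges of $G$ enter $T$. So some path of the decomposition enters $T$ for the last time along a shortcut $(g,z)$, where $g\notin T$ and $z\in T$. The vertex $z$ is bad, so this shortcut was not added by a jump. Hence $z$ is closed and $g\in H^*(z)$.

There is a path from $g$ to $z$ inside $A(z)$. It contains an edge of $\partial T$, and $\partial T=\partial F$ because the pair is isolated. The tail of this edge shows that $A(z)\not\subseteq F$.

Walk along the same flow path backwards from $t$, and let $z'$ be the first closed vertex with $A(z')\not\subseteq F$. We meet $z'$ no later than $z$, so $z'\in T$. By Lemma~\ref{lem:linear}, the spaces $U(\cdot)$ of all earlier closed vertices are contained in $L'_s(t)$, while $U(z')$ is not. Hence $z'$ is marked.

If $z'$ were not bad, we would have $H(z')\subseteq T\subseteq F$. Every edge entering $F\cup A(z')$ would then have its head in $F$, and so would belong to $\partial F$. This would make $F\cup A(z')$ a sink side strictly larger than $F$, which is impossible.
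\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Fix $s$ and draw $t$ uniformly from $\Lambda$. We show that the event that $(s,t)$ is isolated and the query fails has probability $O(1/\kappa)$. Lemmas~\ref{lem:linear} and~\ref{lem:guards} fail with probability $O(1/m)$, and we count this as failure.

By Lemma~\ref{lem:sample}(ii) and Markov's inequality, there are fewer than $\kappa^4$ bad core vertices, except with probability $O(1/\kappa)$. The query makes $O(\kappa^5)$ searches, and a search inspects each edge at most once. The expected number of jumps at bad vertices is therefore
\[
\pi\cdot O(\kappa^5)\cdot O(\kappa^3m/K)=O(1/\kappa).
\]
Suppose that the pair is isolated, that there are fewer than $\kappa^4$ bad core vertices, and that no such jump occurs. Vertices are never closed again, so by Claim~\ref{cl:repair} some round has flow value at most $\lambda(s,t)$. By Claim~\ref{cl:cut}, every round outputs a cut and this round outputs a minimum one. The answer is then correct.

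Let $S$ be the total number of steps. By Claim~\ref{cl:jumps} there are $O(\kappa^{12})$ jumps in total. Each step jumps with probability $\pi$, so
\[
\E[S]=O(\kappa^{12}/\pi)=O(\kappa^{21}m/K).
\]
Flow uses only core edges, shortcuts and inspected edges. The query thus handles $O(\kappa K+S)$ vertices and $O(\kappa(\kappa K+S))$ arcs. We compute the guards of each handled vertex once, in $O(\kappa^{155})$ time. Each search, each computation of $Q$ and each ending of a round needs $O(\kappa^5(\kappa K+S))$ further time, using graph traversals, balanced search trees and Gaussian elimination. There are $O(\kappa^{12})$ of these. The expected query time is therefore
\[
O\bigl(\kappa^{155}(\kappa K+\E[S])\bigr)=O(\kappa^{336}+m/\kappa^4)=O(m/\kappa^4).
\]
We abort a query after $m/\kappa$ time, which adds $O(1/\kappa^3)$ to the failure probability.

A query now uses fewer than $m$ coin flips. We draw $m$ independent bits of bias $\pi$ during preprocessing and use this one sequence for every query. This makes the queries deterministic and does not change the failure probability of any fixed pair. Summing over all pairs gives $O(m^2/\kappa)$ expected failures. The space is dominated by Lemma~\ref{lem:guards}.
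\end{proof}

\section{General Minimum Cut Queries}\label{sec:general}
It remains to remove the degree bound, the uniqueness assumption and the failures.

\subsection{Isolating a Small Cut}
We will break ties with random weights and represent the weights by parallel edges. The usual isolation lemma~\cite{MVV87} has weights as large as the ground set, which we cannot afford. For small sets, its proof works with much smaller weights if they are geometrically distributed. This way of breaking ties is familiar from network decompositions~\cite{LS93}.

\begin{lemma}\label{lem:isolate}
Let $\mathcal C$ be a nonempty family of subsets of $E$, each of size at most $k$, and let $R>1$. Draw independent weights with $\Pr[d_e=j]=R^{-1}(1-1/R)^j$ for integers $j\ge0$. With probability at least $1-k/(R-1)$, exactly one member of $\mathcal C$ has maximum total weight.
\end{lemma}
\begin{proof}
Call $e$ \emph{forced} if it lies in every member of maximum weight, and \emph{ambiguous} if it lies in some of them but not all. An element that lies in all members of $\mathcal C$, or in none, is never ambiguous. For any other $e$, fix the remaining weights. There is an integer $\alpha$ such that $e$ is ambiguous exactly when $d_e=\alpha$, and forced exactly when $d_e>\alpha$. For every integer $\alpha$ we have $\Pr[d_e=\alpha]\le\Pr[d_e>\alpha]/(R-1)$. At most $k$ elements are forced, so the expected number of ambiguous elements is at most $k/(R-1)$. If there is none, the maximum is unique.
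\end{proof}

\subsection{A Data Structure for All Pairs}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eps=10^{-11}$ and $k=\lceil m^\eps\rceil$. Let $\Lambda$ be the set of vertices with in- and out-degree at most $k$. At most $2m/k$ vertices are outside $\Lambda$. For every pair that involves such a vertex, we store the value and a minimum cut. Since $\lambda(u,v)$ is at most the out-degree of $u$, and $\lambda(v,u)$ is at most its in-degree, every $v$ satisfies $\sum_{u\ne v}(\lambda(u,v)+\lambda(v,u))\le2m$. These cuts therefore take $O(m^2/k)$ space.

Draw the weights of Lemma~\ref{lem:isolate} with $R=k^3$. Some weight exceeds $k^4$ with probability at most $me^{-k}=o(1)$, and in that case we draw them all again. Form $G'$ by replacing each edge $e$ by $2k^5-d_e$ parallel copies. Put $\kappa=2k^6$, which is at most $m^{10^{-10}}$ for large $m$. Then $G'$ has at most $\kappa m$ edges, and the vertices of $\Lambda$ have in- and out-degree at most $\kappa$. We apply Theorem~\ref{thm:unique} to $G'$.

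Let $s,t\in\Lambda$ be distinct, and let $\lambda\le k$ be their minimum cut value in $G$. A minimum cut of $G'$ consists of all the copies of the edges of some cut of $G$. A cut with $\lambda$ edges has at most $2k^5\lambda$ copies. A larger cut has at least
\[
(\lambda+1)(2k^5-k^4)>2k^5\lambda
\]
copies. So the minimum cuts of $G'$ correspond to those minimum cuts of $G$ that maximize $\sum_e d_e$. By Lemma~\ref{lem:isolate}, the pair is isolated in $G'$ with probability $1-O(1/k^2)$.

Run the query algorithm on every pair of distinct vertices in $\Lambda$, and map its output to edges of $G$. Check, by a maximum flow computation and a graph traversal, whether the result is a minimum cut. The expected number of pairs that fail this check is $O(m^2/k^2+m^2/\kappa)=O(m^2/k^2)$. Repeat the whole construction until the number is at most twice this bound, which takes $O(1)$ attempts in expectation. Store the failing pairs in a sorted table, each with a minimum cut of at most $k$ edges. This takes $O(m^2/k)$ space.

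A query first looks for a stored answer. If there is none, it runs the deterministic procedure of Theorem~\ref{thm:unique}, whose output on this pair has been checked. The total space is $O(m^2/k)$, and the query time is $O(m/k)$ plus the size of the output.
\end{proof}

\begin{corollary}\label{cor:more}
Problem~\ref{prob:vertex} can be solved with $O(m^{2-\eps})$ space and $O(m^{1-\eps})$ query time. For directed graphs with integer capacities at most $m^{\eps/3}$, exact maximum flow values can be returned with $O(m^{2-\eps/3})$ space and $O(m^{1-\eps/3})$ query time.
\end{corollary}
\begin{proof}
For the first statement, replace each vertex $v$ by an edge $(v^-,v^+)$ and each edge $(u,v)$ by $(u^+,v^-)$. The new graph has at most $3m$ edges, and the answer is $\lambda(s^+,t^-)$. For the second, replace the capacities by parallel edges and apply Theorem~\ref{thm:main} to the resulting graph, which has at most $m^{1+\eps/3}$ edges.
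\end{proof}

\appendix
\section{Inner Products in Subquadratic Space}\label{app:inner}
We prove Lemma~\ref{lem:inner}. The construction is due to Alman and Vassilevska Williams~\cite{AV26} and rests on an identity of Sch\"onhage~\cite{Sch81}. We only choose the parameters.

The lemma is trivial for bounded $D$, so let $D$ be large. By padding, which costs a constant factor, assume that $D=4^h$ with $h$ divisible by four. Put $d=h/4$ and $\ell=10^7h$. Since $10^\ell\le D^{1.7\cdot10^7}$, we have $N\ge D^2\,10^\ell$ even after padding.

\subparagraph{The identity.}
Let $\mathcal A$ consist of three \emph{outer} letters $i\in[3]$ and four \emph{inner} letters $(i,j)\in[2]^2$. Let $\Sigma=\{0\}\cup[3]^2$. For $a\in\F^{\mathcal A}$, extend the $2\times2$ array $(a_{ij})$ to a $3\times3$ array whose third column is zero and whose column sums are zero. For $b\in\F^{\mathcal A}$, extend $(b_{ij})$ so that the third row is zero and the row sums are zero. Define linear maps $\Phi,\Psi:\F^{\mathcal A}\to\F^\Sigma$ by
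\[
(\Phi a)_{ij}=a_i+a_{ij},\quad(\Phi a)_0=-\sum_{i}a_i,\qquad
(\Psi b)_{ij}=b_j+b_{ij},\quad(\Psi b)_0=\sum_{j}b_j.
\]
In $\sum_{\sigma\in\Sigma}(\Phi a)_\sigma(\Psi b)_\sigma$, the products $a_ib_j$ cancel against the term $\sigma=0$. The mixed products vanish because of the row and column sums. What remains is $\sum_{i,j\le2}a_{ij}b_{ij}$. In terms of matrix entries, we obtain:
\begin{enumerate}
\item[(a)] $\sum_\sigma\Phi_{\sigma\alpha}\Psi_{\sigma\beta}$ is one if $\alpha$ and $\beta$ are the same inner letter, and zero otherwise.
\item[(b)] If $\sigma=(i,j)$ and $\alpha,\beta$ are outer letters, then $\Phi_{\sigma\alpha}\Psi_{\sigma\beta}$ is one if $(\alpha,\beta)=(i,j)$, and zero otherwise.
\end{enumerate}

\subparagraph{Encoding the vectors.}
Let $g=\lfloor\binom\ell h^{1/2}\rfloor$, and fix distinct $h$-element sets $P_{uv}\subseteq[\ell]$ for $u,v\in[g]$. Split each of the two lists of vectors into groups of size $N_0=g\,3^{\ell-h}\le N$, padding the last group with zero vectors. Name the vectors of a group $x_{u,I}$ or $y_{v,I'}$, where $u,v\in[g]$ and $I,I'\in[3]^{\ell-h}$. Index their $D$ coordinates by strings of $h$ inner letters.

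A group of $x$-vectors defines an array $a$ indexed by $\mathcal A^\ell$. Consider a string whose inner letters occupy exactly the positions $P_{uv}$ and spell $c$, and whose outer letters spell $I$. Its entry is coordinate $c$ of $x_{u,I}$. All other entries are zero. A group of $y$-vectors defines an array $b$ in the same way, using $y_{v,I}$. For each group we store $\hat a=\Phi^{\otimes\ell}a$ or $\hat b=\Psi^{\otimes\ell}b$. This takes $O(N10^\ell)=O(N^2/D^2)$ space.

Fix one group from each list. For a \emph{pattern} $\tau\in(\Sigma\cup\{*\})^\ell$, let $f(\tau)$ be the sum of $\hat a_\sigma\hat b_\sigma$ over all strings $\sigma$ obtained by replacing the stars of $\tau$ with symbols of $\Sigma$. Suppose that $\tau$ has its stars at $P_{uv}$, and that its other positions hold the pairs $(I_r,I'_r)$ in order. We claim that
\[
f(\tau)=\langle x_{u,I},y_{v,I'}\rangle.
\]
Expand $f(\tau)$ as a bilinear form in $a$ and $b$. By (a), a pair of strings contributes only if the two strings have the same inner letters at all positions of $P_{uv}$. A string with a nonzero entry has exactly $h$ inner letters, so both strings have outer letters everywhere else. By (b), these letters must spell $I$ and $I'$. Every remaining pair has coefficient one, which proves the claim.

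\subparagraph{The table.}
For each pair of groups, we store $f(\tau)$ in a sorted table for all patterns with exactly $h-d$ positions in $\{0,*\}$. We have $\binom\ell{h-d}\le\binom\ell h\bigl(\frac h{\ell-h}\bigr)^d$ and $\binom\ell h9^{\ell-h}\le4N_0^2$. Also $9h/(\ell-h)\le2^{-20}$. The number of these patterns is therefore
\[
\binom\ell{h-d}2^{h-d}\,9^{\ell-h+d}\le4N_0^2\,2^h\Bigl(\frac{9h}{\ell-h}\Bigr)^{h/4}\le4N_0^2\,2^{-4h}=\frac{4N_0^2}{D^2}.
\]
There are $O(N^2/N_0^2)$ pairs of groups, so the tables take $O(N^2/D^2)$ space. They can be computed directly in polynomial time.

\subparagraph{Queries.}
Start from the pattern of the desired inner product, which has $h$ stars and no zeros. Its value is the sum of the ten values obtained by replacing its first star with a symbol of $\Sigma$. Expand recursively in this way. Once $d$ stars have been replaced by nonzero symbols, the pattern is in the table. If the stars run out before that, the value is a single product $\hat a_\sigma\hat b_\sigma$.

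A leaf of the recursion is determined by the positions and values of its at most $d$ nonzero replacements. By the entropy bound $\sum_{j\le h/4}\binom hj\le2^{0.812h}$, the number of leaves is at most
\[
\sum_{j\le h/4}\binom hj9^j\le2^{0.812h}\,9^{h/4}\le D^{0.81}.
\]
Each leaf costs $\log^{O(1)}D$ time, so a query takes $O(D^{5/6})$ time. This proves Lemma~\ref{lem:inner}.

\end{document}
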